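\documentclass{amsart}

\usepackage[margin=1.45in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}[Prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\newtheorem{Ex}[Prop]{Example}
\newtheorem{Rem}[Prop]{Remark}

\renewcommand\ge{\geqslant}
\renewcommand\le{\leqslant}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\e{\varepsilon}
\newcommand\cN{\mathcal N}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\IL{\mathcal{IL}}
\newcommand\fm{\mathfrak m}
\newcommand\norm[1]{\lVert #1\rVert}
\newcommand\secref[1]{\S\ref{#1}}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title{Noetherian deformations in a shrinking ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\emph{Noetherian functions} are polynomials in the solutions of a
system of polynomial partial differential equations. Binyamini and
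Novikov bounded the number of isolated zeros of a Noetherian system
that converge to a given point as a parameter $\e$ tends to zero, with
no assumption on the limiting system.

We give a short proof of their theorem. It involves no induction, and
rests on the fact that integration over the Euler characteristic
preserves right-continuity. The resulting bound is singly rather than
doubly exponential, and it holds for an arbitrary analytic dependence
of the equations on $\e$.
\end{abstract}
\maketitle

\section{Introduction}

When the coefficients of a polynomial system vary, the Bezout theorem
limits the number of isolated solutions that can run into one point,
however degenerate the limiting system may be. Gabrielov
\cite{Gab:Pfaff} proved a statement of the same kind for the Pfaffian
functions of Khovanskii \cite{Kho}. These functions solve triangular
systems of differential equations, which can be removed one at a time.
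For \emph{Noetherian functions}, such as elliptic and modular
functions, no triangular structure is available. The corresponding
estimate is the main theorem of Binyamini and Novikov \cite{BN}.

In this paper we prove a stronger form of that theorem by a direct
argument. We count solutions on all integral manifolds of the
differential system at once, inside a ball that shrinks with the
parameter. In the limit only one integral manifold meets the ball, so
the number we want is bounded by an integral, over the Euler
characteristic, of the limiting count. This integral can be evaluated
at a fixed non-zero value of the parameter. There the system may be
assumed generic, and the question becomes semialgebraic.

\subsection{Noetherian functions}

Let $N=n+m$, and let $z=(x_1,\ldots,x_n,f_1,\ldots,f_m)$ be
coordinates on $\C^N$. Consider the vector fields
\begin{equation}\label{eq:system}
  V_i=\frac{\partial}{\partial x_i}
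      +\sum_{j=1}^m g_{ij}\frac{\partial}{\partial f_j},
  \qquad i=1,\ldots,n,
\end{equation}
where $g_{ij}\in\C[z]$ and $\delta=\max\deg g_{ij}$. They need not
commute. An \emph{integral manifold} is an $n$-dimensional complex
submanifold to which all the $V_i$ are tangent. If one passes through
$p$, we denote its germ by $\Lambda_p$. The functions $x_i$ are
coordinates on it.

\begin{Def}[\cite{GK}]
  A \emph{Noetherian function} of degree at most $d$ is the
  restriction to $\Lambda_p$ of a polynomial in $z$ of degree at most
  $d$.
\end{Def}

Let $\psi^\e_1,\ldots,\psi^\e_n$ be Noetherian functions of degree at
most $d$ on a fixed $\Lambda_p$, depending analytically on
$\e\in(\C,0)$. Count, with multiplicities, their isolated common zeros
that tend to $p$ as $\e\to0$. Following \cite{BN}, we write
$\cN(m,n,\delta,d)$ for the supremum of this count over all systems,
points and families with the given parameters.

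\subsection{Historical sketch}

For $n=1$ the problem is to bound the order of vanishing of a
polynomial along a trajectory of a vector field. Nesterenko \cite{Nes}
did this by commutative algebra. Gabrielov \cite{Gab:VF} obtained a
singly exponential bound by expressing the order through Euler
characteristics of Milnor fibers.

Gabrielov and Khovanskii \cite{GK} extended Gabrielov's method to all
$n$, assuming that $p$ is an isolated zero of the limiting system.
They conjectured an explicit bound without this assumption. Binyamini
and Novikov studied non-isolated intersections for $n=2$ in
\cite{BN:dim2}, and in \cite{BN} they proved Theorem~\ref{thm:BN}
below, which covers Noetherian dependence on $\e$; see also the survey
\cite{NY}. Their proof is an induction on the dimension of the locus
of non-isolated intersections. Each step combines the multiplicity
estimate of \cite{GK}, growth estimates for multiplicity operators
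\cite{BN:mo}, an effective \L ojasiewicz inequality, and an analytic
continuation of zeros along nearby integral manifolds.

Binyamini \cite{B:LN} later proved the conjecture, in a much more
general form which is not restricted to germs, by developing a
cellular parametrization theorem for log-Noetherian functions. His
bounds are stated as unspecified primitive recursive functions, so
they do not give the estimate of Theorem~\ref{thm:BN}.

The argument below is closest to \cite{Gab:VF,GK}. From these papers
we take the plan of perturbing the system until its multiplicities are
bounded in terms of the dimension, integrating over the Euler
characteristic, and estimating the result by real algebraic geometry.
Perturbation by a high power of $\e$ is used in \cite{Gab:Pfaff}. What
we add is the shrinking ball, the use of right-continuity, and the
treatment of zeros on the boundary of the ball. Together these remove
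every assumption on the limiting system.

\subsection{Statement of the result}

\begin{Thm}\label{thm:main}
  We have
  \begin{equation}
    \cN(m,n,\delta,d)\le
    \bigl(\max\{d,\delta\}(m+n)\bigr)^{100\,n(m+n)^2}.
  \end{equation}
\end{Thm}

For $d=0$ there are no isolated zeros, and for $m=0$ the Bezout
theorem gives the bound $d^n$. Both Theorem~\ref{thm:main} and
Theorem~\ref{thm:BN} below are clear in these cases, so we assume from
now on that $d\ge1$ and $N\ge2$.

\begin{Def}[\cite{BN}]
  Let $\psi_1,\ldots,\psi_{n-1},\rho$ be Noetherian functions of
  degree at most $d$ on $\Lambda_p$, and let
  $X=\{\psi_1=\cdots=\psi_{n-1}=0\}$. The \emph{deflicity} of $X$ with
  respect to $\rho$ is the total multiplicity of those isolated points
  of $X\cap\{\rho=y\}$ that tend to $p$ as $y\to\rho(p)$. Its supremum
  for given parameters is denoted by $\cM(m,n,\delta,d)$.
\end{Def}

\begin{Thm}[{\cite[Theorem~1]{BN}}]\label{thm:BN}
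  We have
  \begin{equation}
    \cM(m,n,\delta,d)\le
    \bigl(\max\{d,\delta\}(m+n)\bigr)^{16(m+n)^{20n+3}}.
  \end{equation}
\end{Thm}

\begin{proof}
  Apply Theorem~\ref{thm:main} to the family
  $(\psi_1,\ldots,\psi_{n-1},\rho-\rho(p)-\e)$, and note that
  $100nN^2\le100N^3\le16N^{20n+3}$.
\end{proof}

\begin{Rem}
  For fixed $m,n,\delta$ the proof gives
  $\cN(m,n,\delta,d)=O(d^{2(m+n)})$; see~\eqref{eq:explicit}. This is
  the order obtained in \cite{GK} for isolated intersections. As in
  \cite{BN}, the system~\eqref{eq:system} and the manifold $\Lambda_p$
  are not allowed to move with $\e$.
\end{Rem}

\section{Background}

\subsection{Integrability}\label{sec:integrability}

Let $\IL\subset\C^N$ be the union of all integral manifolds
of~\eqref{eq:system}. The next statement is the only result on
Noetherian functions that we quote.

\begin{Thm}[{\cite[Theorem~4]{GK}}]\label{thm:IL}
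  The set $\IL$ is the common zero set of polynomials of degree at
  most
  \begin{equation*}
    d_\IL=\tfrac12(m+1)(\delta-1)\,[2\delta(n+m+2)-2m-2]^{2m+2}
          +\delta(n+2)-1.
  \end{equation*}
\end{Thm}

Here $\delta\ge1$. For $\delta=0$ we have $\IL=\C^N$, and we put
$d_\IL=0$.

For small $u\in\C^n$, let $\Phi(z,u)$ be the image of $z$ under the
time-one flow of $V_u=\sum u_iV_i$. Its $x$-coordinate is $x+u$. If
$z\in\IL$, then $u\mapsto\Phi(z,u)$ parametrizes $\Lambda_z$. For any
$z$ and any polynomial $R$,
\begin{equation}\label{eq:taylor}
  R(\Phi(z,u))=\sum_{l\ge0}\frac{1}{l!}\,(V_u^lR)(z),
\end{equation}
so the coefficient of $u^\alpha$ is a polynomial in $z$ of degree at
most $\deg R+|\alpha|\delta$.

After a translation we may take $p=0$. The map
$(x,\tau)\mapsto\Phi((0,\tau),x)$ is a holomorphic chart near the
origin. Fix a small polydisc $D^n\times D^m$ centered at $0$ and
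relatively compact in the domain of this chart. Let $U$ be its image,
let $L_\tau$ be the image of $D^n\times\{\tau\}$, and put
$T=\{\tau\in D^m:(0,\tau)\in\IL\}$. For $z\in\IL\cap U$ the identities
$\partial\Phi/\partial u_i=V_i(\Phi)$ hold near $u=0$, and hence for
all $u\in D^n$. Therefore
\begin{equation}
  \IL\cap U=\bigsqcup_{\tau\in T}L_\tau,
\end{equation}
and these $L_\tau$, which we call \emph{leaves}, are integral
manifolds closed in $U$. The leaf $L_0$ represents $\Lambda_p$.

\subsection{Multiplicities}

Let $(\cO,\fm)$ be the local ring of holomorphic germs at
$0\in\C^\nu$. For $G\in\cO^\nu$ put $\mult G=\dim\cO/(G)$. Zeros are
always counted with this multiplicity. We use the Rouch\'e principle:
if $G,G'$ are holomorphic maps to $\C^\nu$ near the closure of a
bounded open set $\Omega\subset\C^\nu$, and $\norm{G'-G}<\norm G$ on
$\partial\Omega$, then they have the same finite number of zeros in
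$\Omega$.

The following rank criterion is standard. It is also the starting
point of \cite{BN:mo}.

\begin{Lem}\label{lem:rank}
  For $j\ge1$, the condition $\mult G\ge j$ is equivalent to the
  vanishing of certain universal homogeneous polynomials, of degree at
  most $j^\nu$, in the Taylor coefficients of $G$ of order less than
  $j$.
\end{Lem}

\begin{proof}
  By Nakayama's lemma the numbers $\dim\cO/((G)+\fm^i)$, $i\ge0$,
  increase strictly until they reach $\mult G$. So $\mult G\ge j$ if
  and only if the linear map $(\cO/\fm^j)^\nu\to\cO/\fm^j$,
  $(c_i)\mapsto\sum c_iG_i$, has a cokernel of dimension at least $j$.
  This is the vanishing of its minors of size
  $\dim\cO/\fm^j-j+1\le j^\nu$.
\end{proof}

\subsection{Integration over the Euler characteristic}

By \emph{definable} we mean globally subanalytic. These sets form an
o-minimal structure, which contains the semialgebraic sets and the
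graphs of analytic functions restricted to compact boxes
\cite{vdD:an}. A positive definable function of $\e>0$ exceeds some
power of $\e$ near $0$ \cite{vdD:an}. Definable maps do not raise
dimension, and those with finite fibers preserve it
\cite[Chapter~4]{vdD}.

Let $\chi$ be the additive Euler characteristic, equal to $(-1)^l$ on
an open $l$-cell. For locally compact definable sets it is the Euler
characteristic of cohomology with compact supports. A function
$w\colon A\to\mathbb Z$ is \emph{constructible} if it is definable and
takes finitely many values, and then
$\int_Aw\,d\chi=\sum_cc\,\chi(w^{-1}(c))$. The Fubini theorem holds:
for a definable map $\pi\colon A\to A'$, the function
$y\mapsto\int_{\pi^{-1}(y)}w\,d\chi$ is constructible, and its
integral over $A'$ is $\int_Aw\,d\chi$. See \cite{Viro} and
\cite[Chapter~4]{vdD}.

Our main tool is a simple consequence of the Fubini theorem. For a
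related statement about sublevel sets see \cite{JM}.

\begin{Lem}\label{lem:right}
  Let $Z$ be constructible on $T\times(0,\e_0)$, and for
  $0\le\e<\e_0$ put $Z^+(\tau,\e)=\lim_{s\downarrow0}Z(\tau,\e+s)$.
  Then for all sufficiently small $\e>0$,
  \begin{equation}
    \int_TZ^+(\tau,0)\,d\chi(\tau)=\int_TZ^+(\tau,\e)\,d\chi(\tau).
  \end{equation}
\end{Lem}

\begin{proof}
  The functions $Z^+$ and $I(\e)=\int_TZ^+(\tau,\e)\,d\chi(\tau)$ are
  constructible, so $I$ equals a constant $c$ on some interval
  $(0,b)$. For each $\tau$, the interval $[0,b)$ is a finite disjoint
  union of intervals $[t,t')$ on which $Z^+(\tau,\cdot)$ is constant.
  Since $\chi([t,t'))=0$, the Fubini theorem gives
  \begin{equation*}
    0=\int_{T\times[0,b)}Z^+\,d\chi=\int_{[0,b)}I\,d\chi=I(0)-c.
    \qedhere
  \end{equation*}
\end{proof}

Finally, write $b(Y)=\dim H^*(Y;\mathbb Q)$.

\begin{Thm}[{\cite[Theorem~3]{Milnor}}]\label{thm:milnor}
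  If $Y\subset\R^l$ is defined by non-strict polynomial inequalities
  whose degrees add up to $\sigma$, then
  $b(Y)\le\frac12(\sigma+2)(\sigma+1)^{l-1}$.
\end{Thm}

\section{Structure of the proof}\label{sec:structure}

In this section we state two propositions and deduce
Theorem~\ref{thm:main} from them. They are proved in
\secref{sec:perturb} and \secref{sec:boundary}.

Fix a family $\psi^\e$ on $L_0$, and let $\mu$ be the number of its
isolated zeros that tend to $0$. We may assume $\mu>0$. Expanding in a
basis of the finite-dimensional space of Noetherian functions of
degree at most $d$, we write $\psi^\e_i=P^\e_i|_{L_0}$, where the
$P^\e_i$ are polynomials of degree at most $d$ with coefficients
holomorphic in $\e$.

The zeros being counted sweep out those components of the germ
$\{\psi^\e(x)=0\}\subset L_0\times\C$ which are curves with $\e$
non-constant. Replacing $\e$ by a power of $\e$ does not change $\mu$.
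By the Puiseux theorem we may thus assume that these zeros are
distinct holomorphic germs $\xi_i(\e)$ with $\xi_i(0)=0$. For small
$\e\ne0$ their multiplicities add up to $\mu$.

\subsection{The perturbed system and the ball}

Given an integer $K\ge2$ and a real polynomial $q$ in one variable,
put
\begin{equation}\label{eq:perturb}
  F_i^\e(z)=P_i^\e(z)+\e^Kq(x_i),\qquad r(\e)=\e+\e^Kq(\e).
\end{equation}
From now on $\e$ is real and positive, and $B_\e$ is the closed ball
$\{z\in\C^N:\norm z^2\le r(\e)\}$.

We need to know how the zeros of $F^\e$ on a leaf cross the sphere
$\partial B_\e$ as $\e$ increases. For $z\in\C^N$ define the following
holomorphic germs in $(u,v,s)\in(\C^n\times\C^n\times\C,0)$:
\begin{equation}\label{eq:G}
  \begin{gathered}
    H(u,s)=F^{\e+s}(\Phi(z,u)),\qquad
    H^*(v,s)=\overline{H(\bar v,\bar s)},\\
    h(u,v,s)=r(\e+s)-\sum_{i=1}^N\Phi_i(z,u)\,\overline{\Phi_i(z,\bar v)},
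    \qquad G_{z,\e}=(H,\,H^*,\,s\,h).
  \end{gathered}
\end{equation}
Thus $G_{z,\e}$ consists of $2n+1$ functions of $2n+1$ variables. For
real $s$ it vanishes at $(u,\bar u,s)$ exactly when
\begin{equation}\label{eq:G-zeros}
  F^{\e+s}(\Phi(z,u))=0,\quad\text{and either }s=0\text{ or }
  \Phi(z,u)\in\partial B_{\e+s}.
\end{equation}

\begin{Prop}\label{prop:perturb}
  Let $k=(2N+2)^{2n+1}$. One can choose $K$, a real polynomial $q$ of
  degree at most $2N+1$, and $\e_0>0$, such that for $0<\e<\e_0$:
  \begin{enumerate}
  \item[(a)] $F^\e|_{L_0}$ has at least $\mu$ isolated zeros in $B_\e$;
  \item[(b)] $\mult G_{z,\e}\le k$ for every $z\in\C^N$.
  \end{enumerate}
\end{Prop}

Fix such a choice, with $\e_0$ so small that $r(\e)>0$ and
$B_\e\subset U$ for $0<\e<\e_0$.

\subsection{Counting zeros on the leaves}

For $z\in\IL$, let $e(z,\e)=\mult H(\cdot,0)$ be the multiplicity of
$F^\e|_{\Lambda_z}$ at $z$. The local algebra of $(H,H^*,s)$ is the
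tensor product of those of $H(\cdot,0)$ and $H^*(\cdot,0)$, and it is
a quotient of the local algebra of $G_{z,\e}$. Hence
$e(z,\e)^2\le k$. In particular, all zeros of $F^\e$ on all leaves are
isolated. Since $L_\tau\cap B_\e$ is compact, the sum
\begin{equation}
  Z(\tau,\e)=\sum_{z\in L_\tau\cap B_\e}e(z,\e),
  \qquad \tau\in T,\quad 0<\e<\e_0,
\end{equation}
is finite. The function $e$ is constructible by Lemma~\ref{lem:rank},
so $Z$ is constructible by the Fubini theorem.

We also need the local version of $Z^+$. Let $z\in\IL\cap B_\e$, and
take a small $\eta>0$ such that $H(u,0)\ne0$ for $0<\norm u\le\eta$.
For small $s>0$ put
\begin{equation}\label{eq:A}
  A(z,s)=\#\{u:\ \norm u<\eta,\ H(u,s)=0,\ \Phi(z,u)\in B_{\e+s}\},
\end{equation}
counting with multiplicities. This is a constructible function of $s$,
and we define
\begin{equation}
  a(z,\e)=\lim_{s\downarrow0}A(z,s).
\end{equation}
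The zeros in~\eqref{eq:A} tend to $u=0$ with $s$, so $a$ does not
depend on $\eta$. By the Rouch\'e principle, $0\le a\le e\le k$. As
$s\to0$, the zeros of $F^{\e+s}$ in $L_\tau\cap B_{\e+s}$ can
accumulate only at the finitely many zeros of $F^\e$ in
$L_\tau\cap B_\e$. Therefore
\begin{equation}\label{eq:local}
  Z^+(\tau,\e)=\sum_{z\in L_\tau\cap B_\e}a(z,\e),\qquad 0<\e<\e_0.
\end{equation}

For fixed $\e\in(0,\e_0)$ and $j\ge1$ let
\begin{equation}
  Y_j=\{z\in\IL\cap B_\e:\mult G_{z,\e}\ge j\}.
\end{equation}
Then $Y_1$ is the zero set of $F^\e$ in $\IL\cap B_\e$, so
$a(\cdot,\e)$ vanishes outside $Y_1$. By
Proposition~\ref{prop:perturb}(b), $Y_{k+1}$ is empty.

\begin{Prop}\label{prop:constant}
  The function $a(\cdot,\e)$ is locally constant on each
  $Y_j\setminus Y_{j+1}$.
\end{Prop}

\subsection{The estimate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  The balls $B_\e$ shrink to the origin, so each leaf other than $L_0$
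  misses $B_\e$ for small $\e$. Thus $Z^+(\tau,0)=0$ for $\tau\ne0$,
  while $Z^+(0,0)\ge\mu$ by Proposition~\ref{prop:perturb}(a). By
  Lemma~\ref{lem:right} we can \emph{fix} $\e>0$ such that
  \begin{equation}\label{eq:key}
    \mu\le\int_TZ^+(\tau,0)\,d\chi=\int_TZ^+(\tau,\e)\,d\chi.
  \end{equation}

  Put $\Delta=\max\{d,\delta\}$. With $\e$ fixed, \eqref{eq:taylor}
  shows that the Taylor coefficients of $G_{z,\e}$ of order less than
  $k$ are polynomials in $z,\bar z$ of degree at most
  $\max\{d,2N+1\}+k\delta\le2k\Delta$. (The exponent $K$ and the
  dependence of $P^\e$ on $\e$ affect only the coefficients of these
  polynomials.) By Lemma~\ref{lem:rank} and Theorem~\ref{thm:IL}, each
  $Y_j$ with $j\le k$ is cut out of $B_\e\subset\R^{2N}$ by real
  polynomial equations $R_i=0$ of degree at most
  \begin{equation}
    D=\max\{d_\IL,\ 2k^{2n+2}\Delta\}.
  \end{equation}
  So $Y_j$ is the compact set given by $\sum R_i^2\le0$ and
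  $\norm z^2\le r(\e)$, and Theorem~\ref{thm:milnor} yields
  $b(Y_j)\le\frac12(2D+4)^{2N}$. Summing over the connected components
  $S$ of $Y_j\setminus Y_{j+1}$, we get
  \begin{equation*}
    \sum_S|\chi(S)|\le\dim H^*_c(Y_j\setminus Y_{j+1})
    \le b(Y_j)+b(Y_{j+1})\le(2D+4)^{2N},
  \end{equation*}
  by the exact sequence of the pair $(Y_j,Y_{j+1})$.

  By Proposition~\ref{prop:constant}, the function $a(\cdot,\e)$ is
  constant on each of these semialgebraic components. In particular it
  is constructible. Its values lie between $0$ and $k$, and there are
  $k$ values of $j$. Hence \eqref{eq:key}, \eqref{eq:local} and the
  Fubini theorem give
  \begin{equation}\label{eq:explicit}
    \mu\le\int_{Y_1}a(z,\e)\,d\chi(z)\le k^2(2D+4)^{2N}.
  \end{equation}

  It remains to simplify. Let $C=\Delta N\ge2$. From $2N+2\le N^3$ we
  get $k\le C^{9n}$ and $2k^{2n+2}\Delta\le C^{37n^2}$. Also
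  $d_\IL\le\frac12C(4C)^{2N}+2C\le C^{7N}$. Thus
  $2D+4\le4D\le C^{38nN}$, and
  $\mu\le C^{18n+76nN^2}\le C^{100nN^2}$.
\end{proof}

\begin{Ex}
  Here is why we integrate $Z^+$ rather than $Z$. Take $n=m=1$,
  $V_1=\partial/\partial x$, $P^\e=(f-\e)x+\e^3$ and $q=0$. On the
  leaf $f=0$ there is one zero $x=\e^2$, so $\mu=1$. For small $\e$
  the zeros in $B_\e$ are simple on their leaves and form a closed
  annulus, so $\int_TZ(\tau,\e)\,d\chi=0$. The difference comes from
  the zeros on $\partial B_\e$ that are about to leave the ball.
\end{Ex}

\section{Good perturbations}\label{sec:perturb}

We prove Proposition~\ref{prop:perturb}. The first lemma chooses $K$,
and the second then chooses $q$.

\subsection{Preserving the zeros}

\begin{Lem}
  There is $K\ge2$ such that, for every $q$, statement (a) holds for
  all sufficiently small $\e>0$.
\end{Lem}

\begin{proof}
  We work in the coordinates $x$ on $L_0$, with $\e$ small. The
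  distance from $\xi_i(\e)$ to the other zeros of $\psi^\e$, truncated
  at $1$, is a positive definable function of $\e$. So there is an
  integer $l\ge1$ such that the closed balls of radius $\e^l$ around
  the $\xi_i(\e)$ are disjoint and contain no further zeros. The
  minimum of $\norm{\psi^\e}$ on their boundaries is again positive
  and definable, so it exceeds $\e^{K-1}$ for some $K\ge2$.

  For any fixed $q$ we have $F^\e-P^\e=O(\e^K)$ on $L_0$. By the
  Rouch\'e principle, $F^\e$ has $\mu$ zeros in these balls. The balls
  lie within $O(\e)$ of the origin, whereas the radius of $B_\e$ is
  asymptotic to $\sqrt\e$.
\end{proof}

\subsection{Bounding the multiplicities}

Take $\e_0$ smaller than the radius of convergence of the coefficients
of $P^\e$.

\begin{Lem}
  For every $K$ there is a real polynomial $q$ of degree at most
  $2N+1$ such that statement (b) holds for all $\e\in(0,\e_0)$.
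\end{Lem}

\begin{proof}
  Fix $z$ and $\e$. For real $q$, formulas \eqref{eq:perturb} and
  \eqref{eq:G} give $G_{z,\e}=G^0+G^1(q)$, where $G^0$ does not depend
  on $q$ and
  \begin{equation*}
    G^1(q)=(\e+s)^K\Bigl(\bigl(q(x_i+u_i)\bigr)_{i=1}^n,\
      \bigl(q(\bar x_i+v_i)\bigr)_{i=1}^n,\ s\,q(\e+s)\Bigr).
  \end{equation*}
  This formula defines $G^1(q)$, linearly in $q$, for all complex
  polynomials of degree at most $2N+1$. Up to the unit $(\e+s)^K$,
  each component of $G^1(q)$ is a polynomial in its own single
  variable. Hence for $q\ne0$,
  \begin{equation}\label{eq:G1}
    \mult G^1(q)\le(2N+1)^{2n}(2N+2)\le k.
  \end{equation}
  By Lemma~\ref{lem:rank}, the condition $\mult(cG^0+G^1(q))>k$
  defines a closed algebraic subset of the complex projective space
  with coordinates $[c:q]$. By~\eqref{eq:G1} it misses the hyperplane
  $c=0$, so it is finite. Taking $c=1$, we see that for each $(z,\e)$
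  only finitely many $q$ violate (b).

  Now consider the set of all
  $(z,\e,q)\in\C^N\times(0,\e_0)\times\R^{2N+2}$ with
  $\mult G_{z,\e}>k$. It is definable by Lemma~\ref{lem:rank}. It has
  finite fibers over $(z,\e)$, so its real dimension is at most
  $2N+1$. Its projection to $\R^{2N+2}$ therefore omits some $q$.
\end{proof}

\section{Crossing the boundary sphere}\label{sec:boundary}

Where the multiplicity of $G_{z,\e}$ is constant, its zero cannot
split. We show that this prevents nearby zeros of $F^{\e+s}$ from
crossing the sphere during a uniform interval $0<s\le s_0$.

\begin{proof}[Proof of Proposition~\ref{prop:constant}]
  We write $H_z$ for the map $H$ of~\eqref{eq:G}. Let
  $z_0\in Y_j\setminus Y_{j+1}$. Choose a small $\eta>0$ such that the
  origin is the only zero of $G_{z_0,\e}$ in
  $W=\{\norm u,\norm v,|s|\le\eta\}$. By the Rouch\'e principle, for
  $z$ near $z_0$ the map $G_{z,\e}$ has exactly $j$ zeros in $W$. If
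  $z\in Y_j$, the origin accounts for all of them. In view
  of~\eqref{eq:G-zeros}, there is thus a neighborhood $O$ of $z_0$ in
  $Y_j\setminus Y_{j+1}$ such that for $z\in O$ and $\norm u\le\eta$:
  \begin{enumerate}
  \item[(i)] $H_z(u,0)=0$ only for $u=0$;
  \item[(ii)] if $0<s\le\eta$ and $H_z(u,s)=0$, then
    $\Phi(z,u)\notin\partial B_{\e+s}$.
  \end{enumerate}
  By (i) and compactness, after shrinking $O$ we can find
  $s_0\in(0,\eta]$ such that
  \begin{enumerate}
  \item[(iii)] $H_z(u,s)\ne0$ for $z\in O$, $\norm u=\eta$ and
    $0\le s\le s_0$.
  \end{enumerate}

  By (i), this one radius $\eta$ may be used in~\eqref{eq:A} for all
  $z\in O$. Let $(z,s)\in O\times(0,s_0]$. By (iii), the map
  $H_z(\cdot,s)$ has finitely many zeros in $\norm u\le\eta$, all
  interior. By (ii), each of them is sent by $\Phi(z,\cdot)$ strictly
  inside or strictly outside $B_{\e+s}$. The Rouch\'e principle,
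  applied near each zero, now shows that $A$ is locally constant on
  $O\times(0,s_0]$. Since $(0,s_0]$ is connected,
  $a(z,\e)=A(z,s_0)$, and this is a locally constant function of
  $z\in O$.
\end{proof}

\end{document}
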